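# From Pettis-norm to strong $\mathcal L^1_E$-convergence: almost lacunary spectra and subspaces with a basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each sequence $\epsilon_n\to0$, a singular probability measure is constructed on the circle whose spectrum lies in a set $\{0,\pm\lambda_1,\pm\lambda_2,\dots\}$ with $\lambda_{n+1}/\lambda_n\ge1+\epsilon_n$. Thus Hadamard's gap condition for absolute continuity cannot be relaxed, and there is a Rajchman set which is not a Riesz set. In other words, a spectral condition can force Pettis-norm convergence without forcing strong convergence. The same set tests both the Radon–Nikodým property and the complete continuity property of an arbitrary Banach space. It is also shown that a space failing the complete continuity property has a subspace with a Schauder basis that fails it.

## 1. Introduction

Loosely put, the Pettis norm sees the oscillation of a vector-valued function one functional at a time, while the Bochner norm sees all of it at once. Balder, Girardi and Jalby [BGJ] made this precise by giving a Bocce oscillation criterion for each of the two modes of convergence in $\mathcal L^1_E$. For uniformly integrable martingales the two modes lead to two properties of the Banach space $E$. All such martingales converge strongly exactly when $E$ has the Radon–Nikodým property (RNP). They are all Cauchy in the Pettis norm exactly when $E$ has the complete continuity property (CCP); see [DU, G].

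The classical examples separating the two modes come from measures on the circle. There strong convergence amounts to absolute continuity, and the Pettis-Cauchy condition amounts to the decay of Fourier coefficients. It is natural to ask whether a restriction on the spectrum that forces the second must force the first. This is the question whether every Rajchman set is a Riesz set. It goes back to the 1970s (cf. [Pi, HP]), and I know of no earlier answer.

In Section 2 it is answered in the negative, by a set as close to Hadamard lacunary as one pleases. This is the main result. In Section 3 the same set is shown to accommodate all vector-valued martingales, so that it tests both the RNP and the CCP. In Section 4 the range is restricted rather than the spectrum: the CCP is shown to be determined by subspaces with a basis, a question left open by Girardi and Johnson [GJ1].

Banach spaces are complex, although Section 4 applies equally to real spaces. On a probability space, $\mathcal L^1_E$ is the space of Bochner integrable functions, with
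$$
\|f\|_1=\int\|f\|,\qquad \|f\|_{\rm Pettis}=\sup_{x^*\in B_{E^*}}\int|x^*f| .
$$
Convergence for $\|\cdot\|_1$ is called *strong*. An operator is *completely continuous* if it maps weakly null sequences to norm null sequences, and $E$ has the CCP if every operator $L^1[0,1]\to E$ is completely continuous.

The circle $\mathbb T$ carries normalized Lebesgue measure. The *spectrum* of a measure $\nu$ is $\{n:\hat\nu(n)\ne0\}$, and $\sigma_k\nu$ is its $k$-th Fejér mean. The group $\Delta=\{-1,1\}^{\mathbb N}$ carries the uniform measure, the coordinates $r_k$, and the Walsh functions $w_S=\prod_{k\in S}r_k$. We identify $L^1(\Delta)$ with $L^1[0,1]$.

## 2. Pettis-Norm vs. Strong Convergence on a Spectrum

Our aim is to determine whether sparseness of the spectrum, short of lacunarity, permits the passage from Pettis-norm to strong convergence.

**Definition 2.1.** A set $\Lambda\subset\mathbb Z$ is a *Riesz set* if every measure with spectrum in $\Lambda$ is absolutely continuous. It is a *Rajchman set* if the Fourier coefficients of every such measure tend to $0$.

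To a measure $\nu$ on $\mathbb T$ associate the uniformly bounded functions
$$
f_k^\nu:\mathbb T\to L^1(\mathbb T),\qquad f_k^\nu(t)=(\sigma_k\nu)(\,\cdot-t).
$$
The following is a form of Costé's theorem on convolution operators (see [DU]).

**Fact 2.2.** *The sequence $(f_k^\nu)$ converges strongly if and only if $\nu$ is absolutely continuous. It is Cauchy in the Pettis norm if and only if $\hat\nu(n)\to0$.*

Indeed, for a trigonometric polynomial $g$ the function $t\mapsto g(\cdot-t)$ has Bochner norm $\|g\|_1$. Its Pettis norm is $\max_n|\hat g(n)|$: Parseval's identity gives one inequality, and testing against characters gives the other. So the implication
$$
\textit{Riesz}\ \Rightarrow\ \textit{Rajchman}\tag{2.1}
$$
is the translation-invariant case of *strong* $\Rightarrow$ *Pettis*.

**Theorem 2.3.** *Let $(\epsilon_n)$ be positive numbers tending to $0$. There are positive integers $\lambda_1<\lambda_2<\cdots$ such that*

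1. *$\lambda_{n+1}/\lambda_n\ge1+\epsilon_n$ for every $n$;*
2. *$\lambda_{n+1}-\lambda_n\to\infty$;*
3. *some singular probability measure $\mu$ has its spectrum in $\Lambda:=\{0,\pm\lambda_1,\pm\lambda_2,\dots\}$.*

**Corollary 2.4.** *The set $\Lambda$ is a Rajchman set and is not a Riesz set. Thus (2.1) is strict.*

Condition (1) is best possible. If $\inf\lambda_{n+1}/\lambda_n>1$, then every measure with spectrum in $\Lambda$ has a density in $L^2$ [Z, Chapter V]. Under (2), the convolution square of every such measure is absolutely continuous, by results of Glicksberg [Gl] and Wallen [W]. Theorem 2.3 shows that the square is needed there.

Two earlier constructions are close to this one. Kozma and Olevskii [KO] found spectra satisfying (1) on which every measurable function is the almost everywhere sum of a trigonometric series. We borrow from them the device of giving each coefficient of a polynomial its own high-frequency carrier. Their carriers are close to one another in measure, whereas ours must be close in $L^1$. Bonami and Révész [BR] concentrated the $L^p$-norm of polynomials with large gaps by using products to amplify the effect of a change of phases. The first lemma below uses the same kind of amplification.

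**Lemma 2.5.** *Let $q\in\mathbb N$ and $\delta>0$. On some cube $\{-1,1\}^s$ there are real multilinear polynomials $b,b_1,\dots,b_q$ such that $|b|=1$, no monomial occurs in two of $b_1,\dots,b_q$, and $\|b_j-b\|_1<\delta$ for each $j$.*

*Proof.* On $\{-1,1\}^2$ put
$$
\alpha=\tfrac12(1+x+y-xy),\qquad \beta=\tfrac12(1+x+y+xy).
$$
Then $|\alpha|=1$ and $\|\beta\|_1=\frac12$. Let $u=\prod_{i\le n}\alpha(x_i,y_i)$ and $v=\prod_{i\le n}\beta(x_i,y_i)$, so that $|u|=1$ and $\|v\|_1=2^{-n}$. The coefficients of $u$ and $v$ agree up to sign. Hence $u+v$ and $u-v$ have no monomial in common.

Take $\ell$ with $2^\ell\ge q$, and take copies $(u_i,v_i)$, $i\le\ell$, on disjoint sets of variables. Put
$$
b=\prod_{i\le\ell}u_i,\qquad b_\tau=\prod_{i\le\ell}(u_i+\tau_iv_i)\quad(\tau\in\{-1,1\}^\ell).
$$
Distinct $b_\tau$ have no monomial in common, and by independence
$$
\|b_\tau-b\|_1\le(1+2^{-n})^\ell-1 .
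$$
This is less than $\delta$ for large $n$. ∎

The next lemma replaces one step of a Riesz product by a polynomial whose spectrum is a small perturbation of an arithmetic progression.

**Lemma 2.6.** *Let $d\in\mathbb N$ and $\delta>0$. There are $M\in\mathbb N$, a function $j:\{1,\dots,M\}\to\{-d,\dots,d\}$, and real trigonometric polynomials $h$ and $R$ with*
$$
\int h=0,\qquad |h|\le1,\qquad \int h^2>1-\delta,\qquad R\ge0,\qquad\int R<\delta,
$$
*such that the following holds. If $N>2d$ is an integer and $\Gamma=\{Nl+j(l):1\le l\le M\}$, then*

1. *$R(Nt)$ has its spectrum in $\{0\}\cup\pm\Gamma$;*
2. *for each trigonometric polynomial $F$ of degree at most $d$ there is a polynomial $G$ with spectrum in $\pm\Gamma$, real if $F$ is real, such that*
$$
|G(t)-F(t)h(Nt)|\le\|F\|_1\,R(Nt)\qquad(t\in\mathbb T).
$$

*Proof.* The Fejér means of $\operatorname{sign}(\cos\theta)$ are real, have mean zero, are bounded by $1$, and converge to it almost everywhere. So there is a polynomial $A$ with spectrum in $\{1,2,\dots\}$ such that $|\operatorname{Re}A|\le1$ and $\int(\operatorname{Re}A)^2>1-\delta$. Lemma 2.5 gives $b$ and $b_j$, $|j|\le d$, on a cube $\{-1,1\}^s$, with
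$$
\|A\|_\infty\sum_j\|b_j-b\|_1<\delta .
$$

Let $p$ be another of these Fejér means. For a multilinear polynomial $c$ put
$$
c^p(\theta)=c(p(\theta_1),\dots,p(\theta_s))\qquad(\theta\in\mathbb T^s).
$$
This is the integral of $c$ against the product probability on the cube whose coordinates have means $p(\theta_i)$. The average over $\theta$ of these probabilities is uniform. Hence $\|c^p\|_\infty\le\|c\|_\infty$ and $\|c^p\|_1\le\|c\|_1$. Take $p$ of such high order that
$$
\int(b^p)^2\cdot\int(\operatorname{Re}A)^2>1-\delta .
$$
Since $p$ has mean zero, each frequency of $\prod_{i\in S}p(\theta_i)$ has nonzero coordinates exactly on $S$. So the $b_j^p$ have pairwise disjoint spectra in $\mathbb Z^s$. By uniform approximation, choose a real trigonometric polynomial $R$ on $\mathbb T^s$ with
$$
R\ge\|A\|_\infty\sum_j|b_j^p-b^p|,\qquad\int R<\delta .
$$

On $\mathbb T^{s+1}$ define
$$
Q=A(\theta_{s+1})\,b^p,\qquad Q_j=A(\theta_{s+1})\,b_j^p,\qquad h=\operatorname{Re}Q .
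$$
Now substitute $\theta_i=K^it$ with $K$ a large integer. On the finitely many frequencies of these polynomials and of $h^2$, the map $(n_i)\mapsto\sum n_iK^i$ is injective and has the sign of the last nonzero coordinate. We obtain polynomials on $\mathbb T$, denoted by the same letters, and $h$ and $R$ have the stated bounds and integrals. Moreover
$$
\sum_j|Q_j-Q|\le R,\tag{2.2}
$$
and the spectra of the $Q_j$ are pairwise disjoint sets of positive integers which miss the spectrum of $R$.

Let $M$ bound all the degrees. Put $j(l)=j$ if $l$ lies in the spectrum of $Q_j$, and $j(l)=0$ if it lies in none of them. Then (1) holds. Given $F$, set
$$
G(t)=\frac12\sum_{|j|\le d}\hat F(j)e^{ijt}\Bigl(Q_j(Nt)+\overline{Q_{-j}(Nt)}\Bigr).
$$
The terms with $Q_j$ have their spectrum in $\Gamma$, and the others in $-\Gamma$. When $F$ is real the two groups of terms are complex conjugates. Replacing every $Q_j$ by $Q$ turns $G(t)$ into $F(t)h(Nt)$. So (2) follows from (2.2) and $|\hat F(j)|\le\|F\|_1$. ∎

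*Proof of Theorem 2.3.* Fix an integer $c\ge2$ with $c\ge1+\sup\epsilon_n$, and a number $0<\eta\le1/10$. We build the list $(\lambda_n)$ in finite stages, together with polynomials $h_k$, $F_k$ and $\phi_k$. Each $F_k$ will be strictly positive, of integral $1$, with all its positive frequencies in the list built so far. Start with the one-term list $\lambda_1=1$ and with $F_0=\phi_0=1$.

At stage $k\ge1$, choose an integer $d_k$ at least as large as the last term of the list, the degree of $\phi_{k-1}$, and $\sum_{i<k}\deg h_i$. Put
$$
\delta_k=\min\{\eta4^{-k},\ \tfrac12\min F_{k-1}\}.
$$
Apply Lemma 2.6 to $d_k$ and $\delta_k$, obtaining $M,j,h,R$. Append the numbers $cd_k,c^2d_k,\dots$ to the list until its length $n$ satisfies $\epsilon_i\le1/(4M)$ for all $i\ge n$.

Since $\sqrt{1+x}\le1+x/2-x^2/16$ for $|x|\le\frac12$, we have $\int\sqrt{1+h/2}<0.99$. Recall that $\int f(t)g(Nt)\to\int f\int g$ as $N\to\infty$ for continuous $f$ and $g$. So we can choose $N_k\ge4d_k$ so large that $N_k-d_k$ is at least $c$ times the last term of the list and, with $h_k(t)=h(N_kt)$,
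$$
\int\sqrt{F_{k-1}(1+h_k/2)}\le0.99\int\sqrt{F_{k-1}} .\tag{2.3}
$$
Append to the list the corresponding set $\Gamma_k=\{N_kl+j(l):l\le M\}$.

Consecutive elements of $\Gamma_k$ differ by at least $N_k/2$, and none exceeds $2N_kM$. Their ratio is therefore at least $1+1/(4M)$. All other consecutive ratios in the list are at least $c$. This gives (1) and (2).

Let $G$ be given by Lemma 2.6 for $F=F_{k-1}$, put $R_k(t)=R(N_kt)$, and define
$$
F_k=F_{k-1}+\tfrac12\Bigl(G+R_k-\int R_k\Bigr).
$$
Then $F_k-F_{k-1}$ has its spectrum in $\pm\Gamma_k$, so $\int F_k=1$. Since $|G-F_{k-1}h_k|\le R_k$,
$$
F_{k-1}(1+h_k/2)-\delta_k/2\ \le\ F_k\ \le\ F_{k-1}(1+h_k/2)+R_k .\tag{2.4}
$$
In particular $F_k>0$. Finish the stage by choosing a trigonometric polynomial $\phi_k$ with $F_k^{-1/2}\le\phi_k\le2F_k^{-1/2}$.

Each Fourier coefficient of $F_k$ is eventually constant. Hence the $F_k$ converge weak\* to a probability measure $\mu$ with spectrum in $\Lambda$. By (2.3) and (2.4),
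$$
\int\sqrt{F_k}\le0.99\int\sqrt{F_{k-1}}+\sqrt{\delta_k},
$$
so $\int\sqrt{F_k}\to0$. All frequencies added after stage $k$ exceed the degree of $\phi_k$, whence $\int\phi_k\,d\mu=\int\phi_kF_k$. If $f$ is the density of the absolutely continuous part of $\mu$, then
$$
\Bigl(\int\sqrt f\Bigr)^2\le\int\phi_kf\cdot\int\frac1{\phi_k}\le\int\phi_kF_k\cdot\int\frac1{\phi_k}\le2\Bigl(\int\sqrt{F_k}\Bigr)^2\longrightarrow0 .
$$
So $\mu$ is singular. ∎

*Proof of Corollary 2.4.* By (3), $\Lambda$ is not a Riesz set. That (2) makes it a Rajchman set is Helson's translation argument [H]. Suppose that $\nu$ has its spectrum in $\Lambda$ and that $\hat\nu(n_i)\to a\ne0$ with $|n_i|\to\infty$. Let $\nu_s$ be the singular part of $\nu$. Along a subsequence, $e^{-in_it}$ converges weak\* in $L^\infty(|\nu_s|)$ to some $\psi$. By the Riemann–Lebesgue lemma,
$$
\widehat{\psi\nu_s}(l)=\lim_i\hat\nu(n_i+l)\qquad(l\in\mathbb Z).
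$$
By (2) this limit is $0$ for $l\ne0$. Thus the singular measure $\psi\nu_s$ equals $a$ times Lebesgue measure, which is impossible. ∎

The same proof applies when $\hat\nu$ merely tends to $0$ off $\Lambda$. So $\Lambda$ is also a Rajchman set in that formally stronger sense.

**Example 2.7 (Pettis $\nRightarrow$ strong).** Let $E=L^1_\Lambda$, the subspace of $L^1(\mathbb T)$ consisting of the functions with spectrum in $\Lambda$. For *every* measure $\nu$ with spectrum in $\Lambda$, the sequence $(f_k^\nu)$ is Pettis-Cauchy in $\mathcal L^1_E$. Yet $(f_k^\mu)$ violates the sequential Bocce criterion of [BGJ] as badly as a sequence of norm-one functions can.

To see this, let $B\subset\mathbb T$ have positive measure $|B|$ and put $g=\mu*(1_B/|B|)$. The average of $f_k^\mu$ over $B$ is $\sigma_kg$, which converges in norm. Each translate of $\mu$ is at distance $2$ from the probability density $g$, and $\|\sigma_k\rho\|_1\to\|\rho\|$ for every measure $\rho$. Hence
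$$
\text{Bocce-osc }f_k^\mu\big|_B:=\frac1{|B|}\int_B\|f_k^\mu(t)-\sigma_kg\|\,dt\longrightarrow2 .
$$

## 3. The Radon–Nikodým Connection

This section shows that the set just constructed is as rich as $\mathbb Z$ for vector-valued convergence problems. Throughout it, $\Lambda$, $\eta$ and the other data are those of the proof of Theorem 2.3.

**Definition 3.1.** A *$\Lambda$-measure* in $E$ is a countably additive, absolutely continuous $E$-valued measure on $\mathbb T$ of bounded variation whose spectrum lies in $\Lambda$.

**Theorem 3.2.** *Let $E$ be a Banach space.*

1. *$E$ has the RNP if and only if $(\sigma_k\nu)$ converges strongly for every $\Lambda$-measure $\nu$ in $E$.*
2. *$E$ has the CCP if and only if $(\sigma_k\nu)$ is Cauchy in the Pettis norm for every $\Lambda$-measure $\nu$ in $E$.*

Properties of this kind were studied for general spectra in [D, RS]. For an infinite Hadamard set the condition in (1) says only that $E$ does not contain $c_0$ [D]. Thus the slightest relaxation of lacunarity can already give the full RNP. The proof uses the following embedding.

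**Lemma 3.3.** *For every Banach space $E$ there are operators $J:\mathcal L^1_E(\Delta)\to\mathcal L^1_E(\mathbb T)$ and $L:\mathcal L^1_E(\mathbb T)\to\mathcal L^1_E(\Delta)$ such that*
$$
LJ=I,\qquad\|J\|\le1+\eta,\qquad\|L\|\le(1-\eta)^{-1},
$$
*and every $Jf$ has its spectrum in $\Lambda$. They commute with functionals: $x^*(Jf)=J(x^*f)$ and $x^*(Lg)=L(x^*g)$, where the operators on the right are those for $E=\mathbb C$.*

*Proof.* Put $H_S=\prod_{k\in S}h_k$ and $a_k=\int h_k^2>1-\delta_k$. The polynomials $h_k$ and $h_k^2$ have their spectra in $N_k\mathbb Z$, and $N_k>2\sum_{i<k}\deg h_i$. Induction on the largest index gives
$$
\int H_SH_{S'}=0\quad(S\ne S'),\qquad\int H_S^2=\prod_{k\in S}a_k .\tag{3.1}
$$

Consider the probability on $\mathbb T\times\Delta$ under which $t$ is uniform and, given $t$, the coordinates $r_k$ are independent with means $h_k(t)$. By (3.1) with $S'=\emptyset$, its marginal on $\Delta$ is uniform. Conditional expectations on the two factors give contractions
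$$
U:\mathcal L^1_E(\Delta)\to\mathcal L^1_E(\mathbb T),\qquad V:\mathcal L^1_E(\mathbb T)\to\mathcal L^1_E(\Delta),
$$
and $Uw_S=H_S$. By (3.1), $VU$ is convolution with the product probability on $\Delta$ whose coordinates have means $a_k$. This probability has an atom of mass $\prod_k(1+a_k)/2$ at the identity. Hence
$$
\|VU-I\|\le\sum_k(1-a_k)\le\eta/3 .
$$

Let $G_\emptyset=1$. If $\max S=k$, apply Lemma 2.6 at stage $k$ to $F=H_{S\setminus\{k\}}$. It gives $G_S$ with spectrum in $\pm\Gamma_k$ and $\|G_S-H_S\|_1\le\delta_k$. So
$$
\sum_S\|G_S-H_S\|_1\le\sum_k2^{k-1}\delta_k\le\eta/2 .\tag{3.2}
$$
Define
$$
Jf=Uf+\sum_S\Bigl(\int fw_S\Bigr)(G_S-H_S).
$$
Then $\|J\|\le1+\eta$ and $\|VJ-I\|\le\eta$. Since $J(xw_S)=xG_S$ for $x\in E$, every $Jf$ has its spectrum in $\Lambda$. Take $L=(VJ)^{-1}V$, with the inverse given by the Neumann series. All these operators commute with functionals. ∎

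*Proof of Theorem 3.2.* Necessity is standard. If $E$ has the RNP, then $\nu$ has a Bochner density, to which its Fejér means converge. If $E$ has the CCP, then integration against $\nu$ is completely continuous on $L^1(|\nu|)$, so $\nu$ has relatively compact range. The densities of the measures $x^*\nu$, $x^*\in B_{E^*}$, then form a relatively compact subset of $L^1$, and on it $\sigma_k$ tends uniformly to the identity.

For sufficiency, let $T:L^1(\Delta)\to E$ be an operator. By (3.2) the series $g=\sum_S(Tw_S)(G_S-H_S)$ converges in $\mathcal L^1_E(\mathbb T)$. Put
$$
\nu(B)=T(V1_B)+\int_Bg .
$$
This measure is absolutely continuous and of bounded variation. For each $x^*$ the density of $x^*\nu$ is $J(T^*x^*)$. So $\nu$ is a $\Lambda$-measure.

Suppose that $\sigma_k\nu$ converges strongly to $F$. Then $x^*F=J(T^*x^*)$, and so $x^*(LF)=T^*x^*$, for every $x^*$. Thus $LF$ is a Bochner density for $T$. Since $T$ was arbitrary, this proves (1).

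Suppose instead that $(\sigma_k\nu)$ is Pettis-Cauchy. Then $\sigma_k$ tends to the identity uniformly on $JT^*(B_{E^*})$, so this set is relatively compact in $L^1(\mathbb T)$. Applying $L$ shows that $T^*(B_{E^*})$ is relatively compact in $L^1(\Delta)$; it is also bounded in $L^\infty$. A weakly null sequence in $L^1$ is uniformly integrable, and therefore tends to $0$ uniformly on such a set. Hence $T$ is completely continuous. This proves (2). ∎

**Remark 3.4.** By Lemma 3.3, $L^1_\Lambda$ contains a complemented copy of $L^1$. So it fails the CCP, although by Corollary 2.4 every convolution operator from $L^1$ into it is completely continuous. For a general $\Lambda\subset\mathbb Z$, the space $L^1_\Lambda$ has the RNP exactly when $\Lambda$ is a Riesz set [LP]. Whether some $L^1_\Lambda$ has the CCP without the RNP is not decided here.

## 4. Subspaces with a Basis

This section is independent of the previous two. Girardi and Johnson [GJ1] showed that a space failing the CCP has a subspace with a finite-dimensional decomposition that fails it. They obtained a basis under additional local hypotheses, such as the failure of cotype. No such hypothesis is needed.

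**Theorem 4.1.** *A Banach space has the CCP if and only if each of its subspaces with a Schauder basis has the CCP.*

The difficulty is that a finite-dimensional subspace cannot in general be enlarged, inside the given space, to one with a good basis [S]. We show that it can when it is repeated along a weakly null sequence.

Let $Z$ be a finite-dimensional normed space. Call a norm on the finitely supported sequences in $Z$ *subsymmetric* if it agrees with the norm of $Z$ on each coordinate, does not increase when a coordinate is deleted, and is unchanged when the nonzero entries are moved without changing their order. Multiplication of the coordinates by scalars of modulus at most $1$ then has norm at most $4$. Write $Z^p$ for the span of the first $p$ coordinates.

The next lemma adapts Pełczyński's idea [Pe] of spreading one copy of $Z$ over many small steps.

**Lemma 4.2.** *There is an absolute constant $C$ with the following property. For each $Z$ and each subsymmetric norm there are $p$, a finite-dimensional Hilbert space $H$, and a subspace of $Z^p\oplus_1H$ which contains the first coordinate copy of $Z$ and has a basis with constant at most $C$.*

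*Proof.* Choose a Euclidean norm with $|z|\le\|z\|\le D|z|$ on $Z$, and a power of two $p\ge(7D)^4$. Call the dyadic intervals of length $1/p$ *cells*. Let $H$ be the space of functions $[0,1)\to Z$ that are constant on cells, with $\|g\|_2=(\int|g|^2)^{1/2}$.

Expand $g=\sum_Iz_I\chi_I$ in the $L^\infty$-normalized Haar system. Here $I$ runs over the dyadic intervals of length greater than $1/p$, together with an index $*$ of length $1$ for the constant function. Order these $p$ indices by decreasing length, with $*$ first, and put
$$
\Phi g=(|I|^{3/4}z_I)_I\in Z^p .
$$
The required subspace is the range of $g\mapsto(\Phi g,\ g-\int g)$. The constant functions give the first copy of $Z$. Since $|\int g|\le\|\Phi g\|$, the norm induced on $H$ is $2$-equivalent to $\|\Phi g\|+\|g\|_2$.

We claim that for an absolute constant $C_1$,
$$
\|\Phi(g1_{[0,t)})\|\le C_1\|\Phi g\|\qquad(t=0,1/p,\dots,1).\tag{4.1}
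$$
Assume $0<t<1$. Let $I_0=*$, and let $I_1\supset\dots\supset I_r$ be the dyadic intervals having $t$ in their interior, so that $|I_i|=2^{1-i}$ for $i\ge1$. Multiplication by $1_{[0,t)}$ either fixes or annihilates every other Haar function. It sends $\chi_{I_i}$ to a combination of the $\chi_{I_j}$ with coefficients of modulus at most $\min(1,|I_i|/|I_j|)$.

In the coordinates given by $\Phi$, this multiplication is therefore a coordinate projection plus a scalar matrix acting on $I_0,\dots,I_r$. The entries of the matrix are bounded by
$$
\Bigl(\frac{|I_j|}{|I_i|}\Bigr)^{3/4}\min\Bigl(1,\frac{|I_i|}{|I_j|}\Bigr)\le2\cdot2^{-|i-j|/4}.
$$
The diagonal $j-i=l$ is a multiplication by scalars followed by an order-preserving move, so its norm is at most $8\cdot2^{-|l|/4}$. Summing over $l$ gives (4.1).

Next, if $g$ equals $z$ on one cell and $0$ elsewhere, then
$$
\|\Phi g\|\le\frac{\|z\|}p\sum_{I\supset\text{cell}}|I|^{-1/4}\le7p^{-3/4}\|z\|\le p^{-1/2}|z|=\|g\|_2 .\tag{4.2}
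$$

Take an orthonormal basis $(e_l)$ of $Z$, and order the functions $1_{\text{cell}}\,e_l$ first by cell and then by $l$. A partial sum of $g$ in this basis has the form $g1_{[0,t)}+g'$, where $g'$ is supported on one cell. Both $g'$ and the partial sum have $\|\cdot\|_2$-norm at most $\|g\|_2$. So (4.1) and (4.2) bound the basis constant. ∎

**Lemma 4.3.** *There is an absolute constant $C'$ with the following property. Let $Y$ be a closed finite-codimensional subspace of an infinite-dimensional space $E$. Let $Z$ be finite-dimensional, and let $S_n:Z\to E$ be linear maps with $S_nz\to0$ weakly for each $z$. Then for each $\epsilon>0$ there are an index $n$, a finite-dimensional subspace $F\subset Y$ with basis constant at most $C'$, and a linear map $S:Z\to F$ with $\|S-S_n\|<\epsilon$.*

*Proof.* Composing with a projection onto $Y$ changes $S_n$ by $o(1)$ in norm, so assume that $S_nZ\subset Y$. By the Ramsey argument of Brunel and Sucheston [BS], pass to a subsequence for which all the limits
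$$
\|(z_1,\dots,z_p)\|:=\lim_{\substack{n_1\to\infty\\ n_1<\dots<n_p}}\Bigl\|\sum_iS_{n_i}z_i\Bigr\|
$$
exist. For each $p$ the convergence is uniform on bounded sets. On the subspace where $\lim\|S_nz\|=0$ we may replace $S_n$ by $0$. Passing to a complement of that subspace, we may assume that $\lim\|S_nz\|$ is a norm on $Z$.

The limit above is unchanged by order-preserving moves. It does not increase when a coordinate is deleted, since by Mazur's theorem arbitrarily late convex combinations of $(S_nz_i)_n$ have arbitrarily small norm. So it is subsymmetric.

Take $p$ and $H$ from Lemma 4.2. For large $n_1<\dots<n_p$, the map $(z_i)\mapsto\sum S_{n_i}z_i$ is a $2$-isomorphism of $Z^p$ onto a subspace $F_0$ of $Y$. Choose a finite-codimensional subspace $Y_0\subset Y$ such that $\|x\|\le2\|x+y\|$ for $x\in F_0$ and $y\in Y_0$. By Dvoretzky's theorem, $Y_0$ contains a $2$-isomorphic copy of $H$. Thus $Z^p\oplus_1H$ embeds in $Y$ with an absolute constant, and its first coordinate goes onto $S_{n_1}Z$. Let $F$ be the image of the subspace given by Lemma 4.2. ∎

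*Proof of Theorem 4.1.* The CCP passes to subspaces. Conversely, suppose that $E$ fails it. By [GJ2, Corollary 4], the operator $f\mapsto(\int fr_n)_n$ from $L^1$ to $\ell_\infty$ factors through every operator on $L^1$ that is not completely continuous. Hence there is $T:L^1(\Delta)\to E$ with $\inf_n\|Tr_n\|>0$.

We choose integers $n_1<n_2<\cdots$, finite-dimensional subspaces $F_k$, and vectors $y_S$. Write $v_S=\prod_{k\in S}r_{n_k}$. Start with $y_\emptyset=T1$, $F_0=\operatorname{span}\{y_\emptyset\}$, $Y_0=E$ and $n_0=0$.

At stage $k$, choose a closed finite-codimensional subspace $Y_k\subset Y_{k-1}$ such that
$$
\|x\|\le2\|x+y\|\qquad(x\in F_0+\dots+F_{k-1},\ y\in Y_k).
$$
Apply Lemma 4.3 to $Y_k$, to $Z=\operatorname{span}\{v_S:S\subset\{1,\dots,k-1\}\}$, and to the maps $z\mapsto T(r_nz)$ with $n>n_{k-1}$. It gives $n_k$, a subspace $F_k\subset Y_k$ with basis constant at most $C'$, and vectors $y_S\in F_k$, for $\max S=k$, such that
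$$
\sum_{\max S=k}\|y_S-Tv_S\|<2^{-k}.
$$

The spaces $F_k$ form a finite-dimensional decomposition of their closed span $X$, with constant at most $2$. Their basis constants are uniformly bounded, so their bases, listed in order, form a Schauder basis of $X$.

The map $w_S\mapsto v_S$ extends to an isometry of $L^1(\Delta)$ into itself. Hence $w_S\mapsto y_S$ extends to an operator $T':L^1(\Delta)\to X$ of norm at most $\|T\|+1$. The sequence $(r_k)$ is weakly null, while
$$
\|T'r_k\|\ge\|Tr_{n_k}\|-2^{-k}.
$$
So $T'$ is not completely continuous, and $X$ fails the CCP. ∎
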